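\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,bm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{{\bm{t}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mean square and zeros of $\GL_d$ $L$-functions]{A degree-independent saving in the mean square of $\GL_d$ $L$-functions, and the distribution of their zeros}
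\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11F70, 11M41}
\keywords{$L$-functions; zero density estimate; second moment; fractional parts}

\begin{abstract}
For every cuspidal $L$-function of degree $d\geq 83$ over $\Q$, we bound the second moment up to height $T$ by $T^{d/2-\delta_d+\eps}$, where $\delta_d>0$ and $\delta_d\to\frac1{12}$ as $d\to\infty$. This gives a zero density estimate that is nontrivial to the left of $\re(s)=1-\frac1d$. We also prove the conjectured asymptotic for the fractional parts of $\gamma\bm\alpha$ in boxes, in every degree, for all $\bm\alpha\in\R^n$ outside a set of Hausdorff dimension $n-1$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Main results}

Write $\mathscr{A}_d$ for the set of unitary cuspidal automorphic representations of $\GL_d$ over $\Q$. For $\pi\in\mathscr A_d$, let $N_\pi(\sigma,T)$ count the nontrivial zeros $\beta+i\gamma$ of $L(s,\pi)$ with $\beta\geq\sigma$ and $|\gamma|\leq T$, and put $N_\pi(T)=N_\pi(0,T)\asymp T\log T$. For the Riemann zeta function, Bohr and Landau showed that almost all zeros lie near the critical line, and Selberg sharpened this to an estimate of the shape
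\begin{equation}\label{eq:selberg}
N_\pi(\sigma,T)\ll T^{1-c(\sigma-\frac12)}\log T
\end{equation}
(see \cite[Chapter 9]{Tit}). Beckwith, Liu, Thorner, and Zaharescu \cite{BLTZ} established \eqref{eq:selberg} for all $\pi\in\mathscr A_2$, and they pointed out that no such bound is available when $d\geq3$.

In large degree, the known estimates only reach zeros close to the edge of the critical strip. The approximate functional equation and the mean value theorem for Dirichlet polynomials give
\begin{equation}\label{eq:trivial}
\int_{-T}^T|L(\tfrac12+it,\pi)|^2dt\ll T^{\frac d2+\eps}\qquad(d\geq2).
\end{equation}
For $d\geq4$ this leads to $N_\pi(\sigma,T)\ll T^{d(1-\sigma)+\eps}$ (compare \cite{MS,YZ}), which says nothing when $\sigma\leq1-\frac1d$. For $d=3$, Dasgupta, Leung, and Young \cite{DLY}, improving on Pal, lowered the exponent in \eqref{eq:trivial} to $\frac43$. For general $\pi$ of degree $d\geq4$, we know of no published improvement of the exponent; see also the discussion in \cite{Sp}. Any improvement implies a subconvex bound for $L(\frac12+it,\pi)$. Nelson \cite{Nel} proved subconvexity in all degrees, with a saving that decays with $d$, but a pointwise bound improves \eqref{eq:trivial} directly only if it saves more than $T^{1/2}$.

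For $d\geq83$, define the positive number
\[
\delta_d=\max\Big\{\frac{19}{546}-\frac{20}{7d},\ \frac1{12}-\frac1{\sqrt d}\Big\}.
\]

\begin{theorem}\label{thm:moment}
Let $d\geq83$ and $\pi\in\mathscr A_d$. If $T\geq2$ and $\eps>0$, then
\[
\int_{-T}^T|L(\tfrac12+it,\pi)|^2dt\ll_{\pi,\eps}T^{\frac d2-\delta_d+\eps}.
\]
\end{theorem}

\begin{theorem}\label{thm:ZDE}
Let $d\geq83$ and $\pi\in\mathscr A_d$. If $\frac12\leq\sigma\leq1$, $T\geq2$, and $\eps>0$, then
\[
N_\pi(\sigma,T)\ll_{\pi,\eps}T^{(d-2\delta_d)(1-\sigma)+\eps}.
\]
\end{theorem}

\begin{remark}
The saving does not decay with the degree: it tends to $\frac1{12}$. The conductor and the archimedean type of $\pi$ are arbitrary, and the Ramanujan conjecture is not assumed. On the other hand, Theorem \ref{thm:ZDE} falls far short of \eqref{eq:selberg}, and our argument gives no improvement of \eqref{eq:trivial} for $d\leq82$.
\end{remark}

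\begin{corollary}
Let $f$ be a non-CM holomorphic newform of weight at least $2$, let $d\geq83$, and fix $\sigma>1-1/(d-2\delta_d)$. All but $o(T)$ of the nontrivial zeros of $L(s,\mathrm{Sym}^{d-1}f)$ with $|\gamma|\leq T$ satisfy $1-\sigma<\beta<\sigma$.
\end{corollary}

\begin{proof}
Newton and Thorne \cite{NT} showed that $\mathrm{Sym}^{d-1}f\in\mathscr A_d$. Apply Theorem \ref{thm:ZDE} and the functional equation.
\end{proof}

We prove Theorem \ref{thm:moment} by bounding the $d$-th power of a mean square. The product $\prod_{j\leq d}L(\frac12+it_j,\pi)$ is the Rankin--Selberg convolution of $\pi$ with an Eisenstein series. Bessel's inequality bounds its mean square over a small window by the norm of a cusp form times a theta series, and Poisson summation saves a factor $T^{cd}$ in this norm. The windows are short in the \emph{coefficients} of the polynomial with roots $t_j/T$. They are therefore long in the $t_j$ when the roots cluster. If all the $t_j$ lie in one interval of length $T^{1-O(1/\sqrt d)}$, then only $T^{O(\sqrt d)}$ windows are needed, and for large $d$ the saving is greater than this loss.

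The use of Bessel's inequality on Rankin--Selberg periods follows Bernstein and Reznikov \cite{BR} and Michel and Venkatesh \cite{MV}. Localized vectors, and their near invariance under a centralizer, come from Nelson and Venkatesh \cite{NV}. Nelson \cite{Nel} built such vectors in the Kirillov model, and he used Eisenstein series to reach standard $L$-functions. We prove what we need about these vectors in Lemma \ref{lem:local}.

\subsection{Fractional parts of ordinates}

Let $\gamma$ run over the ordinates of the nontrivial zeros of $L(s,\pi)$, let $\bm\alpha\in\R^n$, and let $\mathbb B\subseteq\T^n=(\R/\Z)^n$ be a product of intervals. Ford and Zaharescu \cite{FZ} conjectured for $\zeta(s)$ and $n=1$ that
\begin{equation}\label{eq:conj}
\#\{|\gamma|\leq T\colon\{\gamma\bm\alpha\}\in\mathbb B\}=\mathrm{vol}(\mathbb B)N_\pi(T)+T\int_{\mathbb B}g_{\pi,\bm\alpha}(\bm x)\,d\bm x+o(T).
\end{equation}
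The conjecture was extended to other $L$-functions in \cite{FSZ}, and to all $n$ in \cite[(1.15)]{BLTZ}. The density $g_{\pi,\bm\alpha}$ vanishes unless $\bm\alpha$ lies on a \emph{resonant hyperplane}
\begin{equation}\label{eq:hyper}
\Big\{\bm\alpha\in\R^n\colon\bm b\cdot\bm\alpha=\frac ac\,\frac{\log p}{2\pi}\Big\},
\end{equation}
where $\bm b\in\Z^n$ is primitive, $p$ is prime, and $a,c\geq1$ are coprime integers. For generic $\bm\alpha$ on this hyperplane,
\begin{equation}\label{eq:g}
g_{\pi,\bm\alpha}(\bm x)=-\frac2\pi\re\sum_{l\geq1}\frac{\Lambda_\pi(p^{al})}{p^{al/2}}e(-cl\,\bm b\cdot\bm x).
\end{equation}
Here $e(x)=e^{2\pi ix}$, and the $\Lambda_\pi(n)$ are the coefficients of $-L'/L(s,\pi)$. The results of \cite{FZ,BLTZ} treat smooth test functions. For intervals, the error term in \cite{FSZ} is $O(T)$, even on the Riemann hypothesis.

\begin{theorem}\label{thm:boxes}
\begin{enumerate}[(i)]
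\item Let $d\geq1$ and $\pi\in\mathscr A_d$. For all $\bm\alpha\in\R^n$ outside a set of Hausdorff dimension at most $n-1$, the asymptotic \eqref{eq:conj} holds uniformly in $\mathbb B$, with $g_{\pi,\bm\alpha}=0$.
\item Let $\pi\in\mathscr A_2$, and suppose that $\bm b$ has at least two nonzero entries. For all $\bm\alpha$ in \eqref{eq:hyper} outside a set of Hausdorff dimension at most $n-2$, the asymptotic \eqref{eq:conj} holds uniformly in $\mathbb B$, with the density \eqref{eq:g}.
\end{enumerate}
\end{theorem}

\begin{remark}
The dimension in (i) is best possible, since equidistribution fails when $\alpha_1=0$. The proof is a metric argument in the style of Erd\H os and Taylor \cite{ET}, combined in (ii) with the estimates of \cite{BLTZ}. It is independent of Theorem \ref{thm:moment}. It does not settle \eqref{eq:conj} for any prescribed $\bm\alpha$.
\end{remark}

\section{Preliminaries}

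In Sections 2--4, we fix $d\geq2$, $\pi\in\mathscr A_d$, and a small $\eps>0$, and $T$ is large. Implied constants may depend on $\pi$, $\eps$, and fixed test functions. We write $A\lessapprox B$ if $A\ll T^{C\eps}B$ with $C$ depending only on $d$. An error is \emph{negligible} if it can be made smaller than any fixed power of $T$, if necessary by carrying a Taylor expansion far enough.

\subsection{\texorpdfstring{$\GL_d$ $L$}{GLd L}-functions over \texorpdfstring{$\Q$}{Q}}

See \cite{Cog,IK,JS} for the standard facts below. Let $q$ be a positive integer whose prime divisors are the ramified primes of $\pi$. Let $L^q(s,\pi)$ be the Euler product over $p\nmid q$. All local roots have modulus less than $p^{1/2}$, so $|L^q(s,\pi)|\asymp|L(s,\pi)|$ for $\re(s)\geq\frac12$. Let $\lambda(n)$ and $\mu_\pi(n)$ be the coefficients of $L^q(s,\pi)$ and of its reciprocal. Cauchy's identity for Schur polynomials and Rankin--Selberg theory give
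\begin{equation}\label{eq:RS}
\sum_{n\leq X}\big(|\lambda(n)|^2+|\mu_\pi(n)|^2\big)\ll\sum_{n\leq X,\ (n,q)=1}\lambda_{\pi\times\tilde\pi}(n)\ll X.
\end{equation}

\subsection{Whittaker functions and Eisenstein series}

Let $\rG=\GL_d$, let $\rN$ be its upper unipotent subgroup, and let $\rP$ be the subgroup with last row $\be=(0,\dots,0,1)$. Put $[\rG]=\rG(\Q)\backslash\rG(\A)$ and $|g|=|\det g|_\A$. Let $\psi$ be the standard character of $\rN(\Q)\backslash\rN(\A)$, with real component $e(\sum_i n_{i,i+1})$. Over any local field, if $g_v$ denotes a matrix with last row $v$, then
\begin{equation}\label{eq:haar}
\int_{\rN\backslash\rG}f(g)\,dg=\int_v\int_{\rN\backslash\rP}f(pg_v)\,|\det(pg_v)|^{-1}dp\,dv,
\end{equation}
where $dp$ is right invariant.

Let $\tau$ be a generic irreducible unitary representation of $\rG(\R)$, with smooth Whittaker model $\mathcal W(\tau)$. We use two facts. First, $\|W\|^2=\int_{\rN\backslash\rP}|W|^2$ defines a $\rG(\R)$-invariant norm \cite{Bar}. Second, every smooth $\psi$-equivariant function on $\rP(\R)$ with compact support modulo $\rN(\R)$ is the restriction of a unique $W\in\mathcal W(\tau)$ \cite[\S3]{JS}, \cite[Proposition 5]{Jac}.

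Let $\mathcal S$ be a Sobolev norm on $\mathcal W(\pi_\infty)$ of large fixed order. In Iwasawa coordinates on $\rP$, differentiation along a simple root multiplies $W$ by a constant times that root, and the determinant is a monomial in the simple roots. Hence
\begin{equation}\label{eq:det}
\big\||\det|\cdot W\big\|\ll\mathcal S(W).
\end{equation}

For $p\nmid q$, let $W_p$ be the normalized spherical Whittaker function of $\pi_p$. For $p\mid q$, let $W_p$ be the Whittaker function whose restriction to $\rP(\Q_p)$ is supported on $\rN(\Q_p)\rP(\Z_p)$ and equals $1$ on $\rP(\Z_p)$. Replacing $q$ by a power, we may assume that each $W_p$ is fixed by the principal congruence subgroup of level $q$. For $W\in\mathcal W(\pi_\infty)$, let $\phi_W\in\pi$ be the cusp form with Whittaker function $W\otimes\bigotimes_pW_p$.

For $\bt\in\R^d$ with distinct entries, let $\tau_\bt$ be the representation of $\rG(\R)$ unitarily induced from the characters $|\cdot|^{-it_j}$. For $W'\in\mathcal W(\tau_\bt)$, let $E_\bt(W')$ be the corresponding minimal Eisenstein series whose section is normalized spherical at each prime and has Jacquet integral $W'$ at the real place. Its Whittaker function is $\zeta_\bt^{-1}W'$ times the normalized spherical Whittaker functions, where
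\[
\zeta_\bt=\prod_{j<k}\zeta(1-it_j+it_k).
\]
The Jacquet integral is a constant multiple of an isometry, with constant independent of $\bt$ \cite[Appendix A]{FLO}. Langlands' spectral decomposition \cite{MW} (see \cite{Lap} for smooth sections) therefore gives
\begin{equation}\label{eq:bessel}
\int_{\R^d}\sup_{\|W'\|\leq1}|\langle F,E_\bt(W')\rangle|^2d\bt\ll\|F\|^2_{L^2([\rG])}
\end{equation}
for rapidly decreasing $F$ on whose support $|g|$ stays in a compact subset of $\R_{>0}$.

For $\Phi\in C_c^\infty(\R^d\setminus\{0\})$, define the theta series
\[
\Theta(g)=|g|^{1/2}\sum_{v\in\Q^d,\ vg_{\mathrm{fin}}\in\be+q\widehat\Z^d}\Phi(vg_\infty).
\]
Let $\omega\in C_c^\infty(\R_{>0})$, $U>0$, and $F(g)=\omega(|g|/U^d)\phi_W(g)\Theta(g)$. Insert the Mellin transform of $\omega$ on a line far to the right, and unfold the Rankin--Selberg integral as in \cite{JS,Cog}. By \eqref{eq:haar}, the local integrals at $p\mid q$ are positive constants. Thus, for a constant $c_0\neq0$,
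\begin{equation}\label{eq:unfold}
\langle F,E_\bt(W')\rangle=\frac{c_0}{\overline{\zeta_\bt}}\sum_{n\geq1}\frac{a_\bt(n)}{\sqrt n}\int_{\R^d}\Phi(v)\int_{\rN\backslash\rP}\frac{W(pg_v)\overline{W'(pg_v)}}{|\det(pg_v)|^{1/2}}\,\omega\Big(\frac{|\det(pg_v)|}{nU^d}\Big)dp\,dv,
\end{equation}
where $\sum_na_\bt(n)n^{-s}=\prod_{j=1}^dL^q(s+it_j,\pi)$.

\subsection{Lattices}

To $g\in[\rG]$ attach the lattice $\cL_g=\{vg_\infty\colon v\in\Q^d,\ vg_{\mathrm{fin}}\in\widehat\Z^d\}$ of row vectors. Its covolume is $|g|$. We write its dual $\cL_g^*$ as a lattice of column vectors. Let $|g|^{1/d}\nu_1\leq\dots\leq|g|^{1/d}\nu_d$ be the successive minima of $\cL_g$, and put $y(g)=\max\{\nu_d,\nu_1^{-1}\}\geq1$.

A ball of radius $\varrho$ contains $O(\prod_i(1+\varrho/m_i))$ points of a lattice with minima $m_i$, and the minima of the dual lattice are comparable to the $1/m_i$. Minkowski's theorem gives $\prod_i\nu_i\asymp1$, so
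\begin{equation}\label{eq:Pi}
\prod_i\max\{1,\nu_i\}\asymp\prod_i\max\{1,\nu_i^{-1}\}\asymp\prod_i\max\{\nu_i,\nu_i^{-1}\}^{1/2}\leq y(g)^{d/2}.
\end{equation}

\begin{lemma}\label{lem:height}
If $W\in\mathcal W(\pi_\infty)$, $D>0$, and $Y\geq2$, then
\[
\int_{D\leq|g|\leq2D}|\phi_W(g)|^2y(g)^d\,dg\ll\|W\|^2\log Y+\mathcal S(W)^2Y^{-1}.
\]
\end{lemma}

\begin{proof}
By central invariance we may take $D=1$. Let $\Psi$ be the indicator function of the ball $|v|\leq2/Z$. The set where $\nu_1\leq1/Z$ has $|\phi_W|^2$-mass at most
\[
\int_{1\leq|g|\leq2}|\phi_W|^2\sum_{0\neq v\in\cL_g}\Psi(v)\,dg\ll\int_{\rN\backslash\rG(\R)}|W(g)|^2\Psi(\be g)\sum_{n\leq|\det g|}b(n)\,dg,
\]
by unfolding. Here $b(n)\geq0$, and $\sum b(n)n^{-s}$ is $L^q(s,\pi\times\tilde\pi)$ times finitely many local Rankin--Selberg integrals, each convergent at $s=1$. Thus $\sum_{n\leq X}b(n)\ll X$ for all $X>0$. By \eqref{eq:haar} and the invariance of $\|W\|$, the mass is $O(\|W\|^2Z^{-d})$.

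The same argument applies to the form $\phi_W({}^tg^{-1})$ in $\tilde\pi$, and it gives the same bound for the set where $\nu_d\geq Z$. Summing over dyadic $Z\leq Y$ produces the first term. For $y(g)>Y$, use the rapid decay $\phi_W(g)\ll\mathcal S(W)y(g)^{-d}$.
\end{proof}

\subsection{Toeplitz matrices}

For $x=(x_0,\dots,x_{d-1})\in\R^d$, put $x_i=0$ for $i<0$. Let $\varsigma_1\geq\dots\geq\varsigma_d$ be the singular values of the matrix $(x_{i-j})_{0\leq i,j<d}$, and define
\[
\Delta_Q(x)=\prod_{j=1}^d(1+Q\varsigma_j)^{-1/2}.
\]

\begin{lemma}\label{lem:toeplitz}
Let $\mathcal B\subseteq\R^d$ be a fixed ball. If $Q\geq2$ and $\mu>0$, then
\[
\int_{\mathcal B}\ \sup_{x'\in\mathcal B,\ |x'-x|\leq\mu}\Delta_Q(x')\,dx\ll(Q^{-3d/8}+\mu^{3d/4})\log Q.
\]
\end{lemma}

\begin{proof}
The bound is trivial if $\mu\geq\frac12$. Since $\Delta_Q$ decreases in $Q$, we may lower $Q$ and assume that $\mu\leq Q^{-1/2}$. Put $B(x)=\max_i|x_i|Q^{1-i/d}$. We claim that
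\begin{equation}\label{eq:DeltaB}
\Delta_Q(x)\ll(1+B(x))^{-d/2}\qquad(x\in\mathcal B).
\end{equation}
Consider the minors $\mathfrak m_j(x)=\det(x_{j+a-b})_{0\leq a,b<d-j}$ for $0\leq j<d$. If $x_j$ is the first nonzero entry of $x$, then $\mathfrak m_j(x)=x_j^{d-j}$. So these minors have no common zero other than $0$.

Let $B=B(x)>0$ and $x_i^*=x_iQ^{1-i/d}/B$, so that $\max_i|x^*_i|=1$. By compactness, $|\mathfrak m_j(x^*)|\gg1$ for some $j$. The first column of this minor is $O(Q^{1-j/d}/B)$, whence $B\ll Q^{1-j/d}$. Therefore
\[
\Delta_Q(x)^{-2}\geq Q^{d-j}|\mathfrak m_j(x)|=(BQ^{j/d})^{d-j}|\mathfrak m_j(x^*)|\gg B^{d-j}(Q^{1-j/d})^j\gg B^d,
\]
which proves \eqref{eq:DeltaB}.

For $u\geq0$, the points of $\mathcal B$ within $\mu$ of $\{B\leq Q^u\}$ have measure
\[
\ll\prod_{i=1}^d\min\{1,Q^{-1/2}+Q^{u-i/d}\}\ll Q^{-dI(u)},\qquad I(u)=\int_0^1\min\{\tfrac12,\max\{0,v-u\}\}\,dv.
\]
We have $I(u)=\frac38-\frac u2$ for $u\leq\frac12$, and $I(u)=\frac12(1-u)^2$ for $\frac12\leq u\leq1$. Hence $\frac u2+I(u)\geq\frac38$ for all $u\geq0$. A dyadic decomposition in $B$ completes the proof.
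\end{proof}

\section{Proof of Theorem \ref{thm:moment}}

\subsection{Localized vectors}

From now on, $\bt\in[T/4,4T]^d$. Let $\mathfrak g=M_d(\R)$, with matrix units $E_{ij}$, and let $J=\sum_{i<d}E_{i+1,i}$. Define a column vector $w_\bt$ and a companion matrix $\xi_\bt$ by
\[
\prod_{j=1}^d\Big(x+\frac{t_j}{2\pi T}\Big)=x^d-\sum_{j=1}^dw_{\bt,j}x^{j-1},\qquad\xi_\bt=J+w_\bt\be.
\]
This polynomial is the characteristic polynomial of $\xi_\bt$. Note that $w_\bt\ll1$ and $|w_{\bt,1}|\asymp1$. For $\tau=\tau_\bt$, put $\xi_\tau=\xi_\bt$. For $\tau=\pi_\infty$, put $\xi_\tau=J$.

Let $\mathfrak b$ be the space of lower triangular matrices with last row zero, and let $a=\mathrm{diag}(T^{d-1},\dots,T,1)$. For a smooth function $f$ supported in the unit ball of $\mathfrak b$, define $W_\tau[f]\in\mathcal W(\tau)$ by
\[
W_\tau[f]\big(na\exp(T^{-1/2}x)\big)=c_T\psi(n)f(x)\qquad(n\in\rN(\R),\ x\in\mathfrak b),
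\]
with $W_\tau[f]=0$ on the rest of $\rP(\R)$. The constant $c_T>0$ is chosen so that $\|W_\tau[f]\|\asymp\|f\|_2$. We say that such a function $f$ is $O(\kappa)$ if each of its derivatives is $O(\kappa)$. A differential operator of bounded order is $O(\kappa)$ if its coefficients are $O(\kappa)$ on the unit ball, in the same sense.

\begin{lemma}\label{lem:local}
Let $\tau$ be $\pi_\infty$ or $\tau_\bt$. For $X\in\mathfrak g$, there is a differential operator $\mathcal D_X$ such that
\[
\big(X-2\pi iT\tr(\xi_\tau X)\big)W_\tau[f]=W_\tau[\mathcal D_Xf],\qquad\mathcal D_X=O\big(|X|+T^{1/2}|[X,\xi_\tau]|\big).
\]
The bound is uniform in $\bt$.
\end{lemma}

\begin{proof}
We begin with a form of a theorem of Kostant \cite{Kos}. Let $\mathcal U$ be the subalgebra of $U(\mathfrak g_\C)[h]$ generated by an indeterminate $h$ and the elements $\widehat X=hX/(2\pi i)$. The map $\widehat X\mapsto\tr(\xi X)$ identifies $\mathcal U/h\mathcal U$ with the ring of polynomials in a matrix $\xi$. Symmetrization gives central elements $C_1,\dots,C_d\in\mathcal U$ that reduce to the coefficients of the characteristic polynomial.

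Let $\mathcal I$ be the right ideal generated by $\widehat E_{ij}-\delta_{j,i+1}$ for $i<j$. Grade $\mathcal U$ by $\deg h=1$ and $\deg\widehat E_{ij}=i-j+1$. Then $\mathcal I$ and the $C_k$ are homogeneous, and $\mathcal U/\mathcal I$ lies in nonnegative degrees by the Poincar\'e--Birkhoff--Witt theorem. Modulo $h$, this quotient is the ring of polynomials on the matrices $\xi$ that agree with $J$ below the diagonal. For such $\xi$, the last column is a polynomial in the other entries and the coefficients of the characteristic polynomial. Those other entries are constants or the coordinates $\tr(\xi X)$ with $X\in\mathfrak b$. Induction on the degree now shows that $\mathcal U/\mathcal I$ is spanned over $\C[h,C_1,\dots,C_d]$ by the monomials in $\widehat{\mathfrak b}$.

Set $h=1/T$. The functional $W\mapsto W(a)$ annihilates $\mathcal IW$. By the Harish-Chandra isomorphism, $C_k$ acts on $\tau$ as the corresponding coefficient of the characteristic polynomial of $\xi_\tau$, up to $O(h)$. Hence
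\[
(\widehat XW)(a)=(u_XW)(a)\qquad\text{for all }W\in\mathcal W(\tau).
\]
Here $u_X$ is linear in $X$, and it is a polynomial in $\widehat{\mathfrak b}$ of bounded degree, with coefficients $O(|X|)$ and constant term $\tr(\xi_\tau X)+O(h|X|)$. Replacing $W$ by $\tau(p)W$ and $X$ by $pXp^{-1}$, we find that
\[
(\widehat XW)(ap)=\big((\mathrm{Ad}(p^{-1})u_{pXp^{-1}})W\big)(ap)\qquad(p\in\rP(\R)).
\]
Thus $\widehat X$ acts on restrictions to $\rP(\R)$ as a differential operator, and it does not enlarge supports. In the coordinates $p=\exp x$ with $x\in\mathfrak b$ small, it is a polynomial in $h\partial_x$ with bounded smooth coefficients. After the substitution $x\mapsto h^{1/2}x$, it acts on $f$ as
\[
\tr(\xi_\tau X)+h^{1/2}L_X+O(h|X|),
\]
where $L_X$ is a linear combination of the $x_i$ and $\partial_{x_i}$, with constant coefficients that are linear in $X$ and $O(|X|)$.

The relation $[\widehat X,\widehat Y]=\frac h{2\pi i}\widehat{[X,Y]}$ shows that the scalar $[L_X,L_Y]$ satisfies
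\[
2\pi i[L_X,L_Y]=\tr([\xi_\tau,X]Y)+O(h^{1/2}|X||Y|).
\]
The matrix $\xi_\tau$ lies in a fixed compact set of regular matrices. So the alternating form on the right has rank $d^2-d=2\dim\mathfrak b$, and its nonzero singular values are $\gg1$. It follows that each $x_i$ and each $\partial_{x_i}$ equals $L_Y$ for some complex $Y\ll1$. Taking commutators with these gives $L_X=O(|[\xi_\tau,X]|+h^{1/2}|X|)$, which proves the lemma.
\end{proof}

We record two consequences for $f=O(1)$. If $|X|\leq1$ and $\mathcal D_X=O(T^{-\eps})$, then Taylor's formula gives
\begin{equation}\label{eq:translate}
\tau(e^X)W_\tau[f]=e\big(T\tr(\xi_\tau X)\big)W_\tau[f+O(T^{-\eps})]+W_{\mathrm{err}},
\end{equation}
where $\|W_{\mathrm{err}}\|$ is negligible. For $\tau=\pi_\infty$, so is $\mathcal S(W_{\mathrm{err}})$. Next, write $\phi[f]$ for $\phi_W$ with $W=W_{\pi_\infty}[f]$. Since $\mathcal S(W)\ll T^{O(1)}$, Lemma \ref{lem:height} gives
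\begin{equation}\label{eq:mass}
\int_{|g|\asymp D}|\phi[f](g)|^2y(g)^d\,dg\ll\log T.
\end{equation}

\subsection{A mean value for theta series}

Fix a point $\bt^0$, and write $w=w_{\bt^0}$ and $\xi=\xi_{\bt^0}$. Let
\[
T^{1/5}\leq r\leq T^{1/4},\qquad T^{-\eps}\leq U\leq r,\qquad Q=T^{1/2}/r,\qquad\eta=rT^{-1/2-\eps}.
\]
Fix nonnegative, nonzero bump functions $f$ and $b$, supported in the unit balls of $\mathfrak b$ and $\R^d$. Form $\Theta$ with
\[
\Phi(v)=b\big(T^\eps(v-v_0)\big)e(vw_0),\qquad v_0=T^{1/2}\be,\qquad w_0=T^{1/2}w.
\]
For fixed $\omega$, put $\varphi(g)=\omega(|g|/U^d)\phi[f](g)$ and $F=F_\omega=\varphi\Theta$. Let $\mathfrak a=\R[J]$ and $\mathfrak z=\R[\xi]$. These are commutative algebras of dimension $d$. Define $\widetilde F_\omega(g)$ to be the average of $e(-T\tr(\xi Y))F_\omega(ge^Y)$ over $Y\in\mathfrak z$ with $|Y|\leq\eta$.

\begin{proposition}\label{prop:theta}
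We have $\|\widetilde F_\omega\|^2\lessapprox Q^{-3d/8}+(U/r)^{d/2}$.
\end{proposition}

\begin{proof}
Write $z=e^Y$ and $F^z(g)=F(gz)$. Since $\mathfrak z$ is commutative,
\begin{equation}\label{eq:open}
\|\widetilde F_\omega\|^2\ll\eta^{-d}\int_{Y\in\mathfrak z,\ |Y|\leq2\eta}|\langle F^z,F\rangle|\,dY.
\end{equation}

\emph{Step 1: averaging over $\mathfrak a$.} Fix $Y$. For bounded $X\in\mathfrak a$, the matrices $X/r$ and $z^{-1}Xz/r$ commute with $J$ up to $O(\eta/r)$. Their operators in Lemma \ref{lem:local} are therefore $O(T^{-\eps})$. Put
\[
G_X(g)=e(-\ell(X))\,(\varphi^z\overline\varphi)(ge^{X/r}),\qquad\ell(X)=Tr^{-1}\tr\big(J(z^{-1}Xz-X)\big).
\]
By the product rule, Cauchy--Schwarz, and \eqref{eq:mass}, every derivative of $X\mapsto G_X$ of order $M$ has norm $O(T^{-M\eps}\log T)$ in $L^1([\rG],y^d\,dg)$. Choose $\kappa\in C_c^\infty(\mathfrak a)$ with integral $1$ and vanishing moments of orders $1,\dots,M-1$. For large $M$, the difference $G_0-\int\kappa(X)G_X\,dX$ is negligible in this norm. Also, $|\Theta(g)|^2\ll T^{O(1)}y(g)^d$ for $|g|\asymp U^d$, by \eqref{eq:Pi}. So, up to a negligible error,
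\begin{equation}\label{eq:K}
\langle F^z,F\rangle=\int_{[\rG]}\varphi^z\overline\varphi\,K\,dg,\qquad K(g)=\int_{\mathfrak a}\kappa(X)e(-\ell(X))(\Theta^z\overline\Theta)(ge^{-X/r})\,dX.
\end{equation}

\emph{Step 2: Poisson summation.} The sum defining $\Theta(g)$ runs over a coset $v_g+q\cL_g$. Write the two variables in $\Theta^z\overline\Theta$ as $v+k$ and $v$, and apply Poisson summation in $v$. Put
\[
k_0=v_0z^{-1}-v_0,\qquad l_0=zw_0-w_0,\qquad\text{so that}\quad k_0,\,l_0\ll rT^{-\eps}.
\]
The result is
\[
(\Theta^z\overline\Theta)(g)=\frac{|\det z|^{1/2}e(v_0l_0)}{q^d}\sum_{k\in q\cL_g}\ \sum_{l\in q^{-1}\cL_g^*}e(v_gl)\,e(kzw_0-v_0l)\,B_0(k-k_0,l-l_0),
\]
where
\[
B_0(k,l)=\int_{\R^d}b\big(T^\eps(x+k)z\big)b(T^\eps x)e(-xl)\,dx.
\]
The function $B_0$ vanishes unless $k\ll T^{-\eps}$, and $\partial_k^\alpha\partial_l^\beta B_0\ll T^{\eps|\alpha|}(1+T^{-\eps}|l|)^{-A}$ for every $A$.

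Replacing $g$ by $ge^{-X/r}$ replaces $(k,l)$ by $(ke^{-X/r},e^{X/r}l)$ and leaves $v_gl$ unchanged. Hence $K(g)\ll\sum_{k,l}|I(k,l)|$, where
\[
I(k,l)=\int_{\mathfrak a}\kappa(X)B_0(ke^{-X/r}-k_0,\,e^{X/r}l-l_0)\,e\big(ke^{-X/r}zw_0-v_0e^{X/r}l-\ell(X)\big)\,dX.
\]
This integral vanishes unless $|k-k_0|\leq1$. It is $O((T^{-\eps}|l-l_0|)^{-A})$ if $|l-l_0|>T^{2\eps}$. For the remaining pairs $(k,l)$, the amplitude has bounded derivatives in $X$.

\emph{Step 3: the phase.} Consider one of the remaining pairs. Since $w\be=\xi-J$, and since $Y$ commutes with $\xi$ and $X\in\mathfrak a$ commutes with $J$, we have
\[
\be XYw-\be YXw=\tr\big((\xi-J)[X,Y]\big)=0.
\]
Also $k_0=-v_0Y+O(1)$ and $l_0=Yw_0+O(1)$, because $T^{1/2}\eta^2\leq1$. It follows that, for $X\in\mathfrak a$,
\[
kXzw_0=k_0Xw_0+O(T^{1/2}|X|),\qquad v_0Xl=-k_0Xw_0+O(T^{1/2+2\eps}|X|).
\]
For $j\geq2$, the term of degree $j$ in the phase is therefore
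\[
\frac1{j!\,r^j}\Big((1+(-1)^j)k_0X^jw_0+O(T^{1/2+2\eps}|X^j|)\Big),
\]
where the error is a linear form in $X^j$. The terms with $j\geq3$ have sum $O(T^{1/2+2\eps}r^{-3})=O(1)$, together with all derivatives, so we absorb them into the amplitude. The quadratic term is $Q\beta(X^2)$, where $\beta$ is a linear form on $\mathfrak a$ with
\[
\beta(X)=r^{-1}k_0Xw+O(T^{2\eps}r^{-1}|X|).
\]

In the basis $1,J,\dots,J^{d-1}$, the form $\beta(X^2)$ has matrix $(\beta(J^{i+j}))$. Reversing the rows gives $(x_{i-j})$ with $x_i=\beta(J^{d-1-i})$. Diagonalize the form orthogonally, and separate the variables in the amplitude by Fourier inversion. The second derivative test in each variable then gives $I(k,l)\ll\Delta_Q(x)$.

Let $x(k_0)=(r^{-1}k_0J^{d-1-i}w)_{0\leq i<d}$, and let $\Delta^*(k_0)$ be the supremum of $\Delta_Q$ within distance $T^{3\eps}/r$ of $x(k_0)$. For $|g|\asymp U^d$, a unit ball contains $\ll\prod_i(1+U\nu_i)\lessapprox U^dy(g)^{d/2}$ points $l$, by \eqref{eq:Pi}. Since $\Delta^*(k_0)\gg Q^{-d/2}$, the tail in $l$ is absorbed. We conclude that $|K(g)|\lessapprox K^*(k_0,g)$, where
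\[
K^*(k_0,g)=U^dy(g)^{d/2}\Delta^*(k_0)\,\#\{k\in\cL_g\colon|k-k_0|\leq2\}.
\]
If $|k-k_0|\leq1$, then $|kz-k_0|\leq2$. So $|K(g)|\lessapprox K^*(k_0,gz)$ as well. Using $|\varphi^z\varphi|\leq|\varphi^z|^2+|\varphi|^2$ in \eqref{eq:K}, we obtain, up to a negligible error,
\begin{equation}\label{eq:Kstar}
|\langle F^z,F\rangle|\lessapprox\int_{[\rG]}|\varphi(g)|^2K^*(k_0,g)\,dg.
\end{equation}

\emph{Step 4: averaging over $Y$.} The rows $\be,\be\xi,\dots,\be\xi^{d-1}$ have determinant $\pm1$. Hence $Y\mapsto k_0$ is injective on $|Y|\leq2\eta$, with Jacobian $\asymp T^{d/2}$. By \eqref{eq:mass}, \eqref{eq:open}, and \eqref{eq:Kstar}, it suffices to prove that
\begin{equation}\label{eq:goal}
r^{-d}\int_{|k_0|\leq r}K^*(k_0,g)\,dk_0\lessapprox y^d\big(Q^{-3d/8}+(U/r)^{d/2}\big)
\end{equation}
for $|g|\asymp U^d$, where $y=y(g)$.

Put $\mu=\min\{1,yU/r\}$, and divide the range of $k_0$ into cubes of side $\mu r\geq T^{-\eps}$. On each cube, the mean value of $\#\{k\in\cL_g\colon|k-k_0|\leq2\}$ is
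\[
\lessapprox(\mu r)^{-d}\prod_i\Big(1+\frac{\mu r}{U\nu_i}\Big)=U^{-d}\,\Xi,\qquad\Xi=\prod_i\Big(1+\frac{U\nu_i}{\mu r}\Big).
\]
The linear map $k_0/r\mapsto x(k_0)$ has bounded entries and determinant $\pm w_1^d$, so its inverse is bounded. Lemma \ref{lem:toeplitz} now shows that the left side of \eqref{eq:goal} is
\[
\lessapprox y^{d/2}\,\Xi\,(Q^{-3d/8}+\mu^{3d/4}).
\]
If $\mu<1$, then $\Xi\ll1$ and $\mu^{3d/4}\leq(yU/r)^{d/2}$. If $\mu=1$, write $yU/r=y^\vartheta$ with $0\leq\vartheta\leq1$. As $\nu_i\leq y$, we have $U\nu_i/r=\nu_iy^{\vartheta-1}\leq\nu_i^\vartheta$. By \eqref{eq:Pi}, $\Xi\ll y^{\vartheta d/2}=(yU/r)^{d/2}$. In both cases \eqref{eq:goal} follows.
\end{proof}

\subsection{A product of $d$ Dirichlet polynomials}

Put $N=T^{d/2}/U$ and
\[
S_\bt(\omega)=\sum_{n\geq1}\frac{a_\bt(n)}{\sqrt n}\,\omega\Big(\frac{N^d}n\Big).
\]
The \emph{window} around $\bt^0$ is the set of $\bt\in[T/4,4T]^d$ with $|w_\bt-w|\leq(rT^{1/2})^{-1}$.

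\begin{proposition}\label{prop:window}
For every window $\mathcal V$,
\[
\int_{\mathcal V}|S_\bt(\omega)|^2\frac{d\bt}{|\zeta_\bt|^2}\lessapprox T^{d^2/2}\big(Q^{-3d/8}+(U/r)^{d/2}\big).
\]
\end{proposition}

\begin{proof}
Let $\bt\in\mathcal V$ and $\tau=\tau_\bt$. For $Y\in\mathfrak z$ with $|Y|\leq\eta$, we have $T\tr((\xi_\bt-\xi)Y)\ll T^{-\eps}$ and $[Y,\xi_\bt]\ll T^{-1}$. Move the average over $Y$ onto the Eisenstein series, and apply \eqref{eq:translate}. This gives
\[
\langle\widetilde F_\omega,E_\bt(W_\tau[f])\rangle=\langle F_\omega,E_\bt(W')\rangle,
\]
where $W'=W_\tau[f+O(T^{-\eps})]$ up to a vector of negligible norm.

We evaluate the right side by \eqref{eq:unfold}. For $v$ in the support of $\Phi$, take $g_v=T^{1/2}e^X$, where $X$ has last row $x\ll T^{-1/2-\eps}$ and all other rows zero. Then
\[
v=T^{1/2}\big(\be+x+O(|x|^2)\big),\qquad\tr(JX)=0,\qquad\tr(\xi_\bt X)=xw_\bt.
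\]
The scalar $T^{1/2}$ acts by constants of modulus $1$, and \eqref{eq:translate} applies to $e^X$ in both representations. The error vectors contribute negligibly. Indeed, by \eqref{eq:RS}, the sum over $n$ produces a weight $O(T^{O(1)}|\det p|)$, and we may use Cauchy--Schwarz and \eqref{eq:det}.

In the main term, $\overline{W'}$ carries the phase $e(-Txw_\bt)$, and $\Phi$ carries the phase $e(T\be w+Txw+O(T^{-2\eps}))$. Their product is constant up to a factor $1+O(T^{-\eps})$. On the support of the main term, $|\det(pg_v)|=T^{d^2/2}u$ with $u=1+O(T^{-1/2})$. Therefore, up to a negligible error,
\[
\overline{\zeta_\bt}\,\langle\widetilde F_\omega,E_\bt(W_\tau[f])\rangle=\sum_{n\geq1}\frac{a_\bt(n)}{\sqrt n}\int\omega\Big(\frac{uN^d}n\Big)\,dm_\bt(u).
\]
Here $m_\bt$ is a complex measure that is independent of $\omega$ and supported on $1+O(T^{-1/2})$. Its total variation and the modulus of its total mass are both $\asymp T^{-d^2/4-d\eps}$.

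Expand in powers of $\log u$, and put $\omega_j=(x\frac d{dx})^j\omega$. After division by the total mass, the right side is $S_\bt(\omega)+\sum_{1\leq j<M}O(T^{-j/2})S_\bt(\omega_j)$, up to a negligible error. We apply this to each $\omega_j$ and solve the resulting triangular system. This yields
\[
|S_\bt(\omega)|\lessapprox T^{d^2/4}|\zeta_\bt|\sum_{0\leq j<M}|\langle\widetilde F_{\omega_j},E_\bt(W_\tau[f])\rangle|+T^{-A}.
\]
Since $\zeta_\bt^{-1}\lessapprox1$, the result follows from \eqref{eq:bessel} and Proposition \ref{prop:theta}.
\end{proof}

For a fixed $V\in C_c^\infty(\R_{>0})$, let $D_N(t)=\sum_n\lambda(n)n^{-1/2-it}V(n/N)$.

\begin{proposition}\label{prop:cluster}
Let $1\leq m\leq d$ be an integer, and put $\theta=\frac1m+\frac{m-1}{2d}$. Then
\[
\int_{T/2}^{3T}|D_N(t)|^2dt\lessapprox T^{d/2}(rT^{1/2})^{\theta}\big(Q^{-3/8}+(U/r)^{1/2}\big).
\]
\end{proposition}

\begin{proof}
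Put $R=(rT^{1/2})^{1/m}$, and let $I\subseteq[T/2,3T]$ be an interval of length $T/R\geq T^{1/4}$. Choose $\omega$ so that $\omega(N^d/(n_1\cdots n_d))=1$ whenever $\prod_jV(n_j/N)\neq0$. Writing $V(x)=\int\widetilde V(u)x^{-iu}du$, we have
\[
\prod_{j=1}^dD_N(t_j)=\int_{\R^d}S_{\bt+\bm u}(\omega)\prod_{j=1}^d\widetilde V(u_j)N^{iu_j}\,d\bm u.
\]
The function $\widetilde V$ decays rapidly. Thus $(\int_I|D_N|^2)^d\ll\int_{(I')^d}|S_\bt(\omega)|^2d\bt+1$, where $I'$ is $I$ lengthened by $O(T^\eps)$.

Next we insert the weight $|\zeta_\bt|^{-2}$. Divide $(I')^d$ into cubes of side $\asymp T^{-\eps}$. On at least half of each cube, all the gaps $|t_j-t_k|$ exceed $T^{-2\eps}$, and there $\zeta_\bt\lessapprox1$. On the whole cube, $S_\bt(\omega)$ differs negligibly from a polynomial of bounded degree. By Remez's inequality, the $L^2$ norm of this polynomial on the cube is bounded by a constant times its norm on any subset of half the volume. Hence
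\[
\Big(\int_I|D_N(t)|^2dt\Big)^d\lessapprox\int_{(I')^d}|S_\bt(\omega)|^2\frac{d\bt}{|\zeta_\bt|^2}+1.
\]

Finally we count windows. Let $t_*\in I$, and expand $\prod_j(x+t_j/(2\pi T))$ in powers of $x+t_*/(2\pi T)$. For $\bt\in(I')^d$, the coefficient of the $(d-j)$-th power is $O(R^{-j})$. The vector $w_\bt$ is the image of these coefficients under a bounded affine map. So the number of windows needed to cover $(I')^d$ is
\[
\ll\prod_{j=1}^d(1+R^{m-j})\ll R^{m(m-1)/2}.
\]
Apply Proposition \ref{prop:window} to each window, take $d$-th roots, and sum over $O(R)$ intervals $I$. The total loss is $R^{1+m(m-1)/(2d)}=(rT^{1/2})^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
Replacing $\pi$ by $\tilde\pi$ treats negative $t$, so we need only consider $[T,2T]$. Apply the approximate functional equation \cite[Theorem 5.3]{IK} with a smooth dyadic partition, and extract the part of $n$ that divides $q^\infty$. For a suitable fixed $V$, this gives
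\[
\int_T^{2T}|L(\tfrac12+it,\pi)|^2dt\lessapprox T+\sup_{N\leq T^{d/2+\eps}}\int_{T/2}^{3T}|D_N(t)|^2dt.
\]
Let $0<\delta<\frac1{12}$. If $N\leq T^{d/2-\delta}$, then the last integral is $O(T+N)$, by \eqref{eq:RS} and the mean value theorem. Otherwise $T^{-\eps}\leq U\leq T^\delta$, and we use Proposition \ref{prop:cluster} with $r=T^\varrho$. It gives the bound $\lessapprox T^{d/2-\delta}$ provided that
\begin{equation}\label{eq:conditions}
\delta+(\tfrac12+\varrho)\theta\leq\tfrac38(\tfrac12-\varrho),\qquad\tfrac32\delta+(\tfrac12+\varrho)\theta\leq\tfrac12\varrho.
\end{equation}

First take $\varrho=\frac3{14}$ and $m=13$. Both right sides equal $\frac3{28}$, and \eqref{eq:conditions} holds with
\[
\delta=\frac1{14}-\frac{10}{21}\theta=\frac{19}{546}-\frac{20}{7d}.
\]
This is positive for $d\geq83$. For $d>144$, we may instead take $\varrho=\frac14$ and $m=\lceil\sqrt{2d}\,\rceil$, so that $\theta\leq\sqrt{2/d}$. The conditions become $\delta\leq\frac3{32}-\frac34\theta$ and $\delta\leq\frac1{12}-\frac12\theta$. Both hold with $\delta=\frac1{12}-d^{-1/2}$.
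\end{proof}

\section{Proof of Theorem \ref{thm:ZDE}}

We use classical zero detection, as in \cite[Chapter 12]{Mon1}. Put $Y=T^{d/2-\delta_d}\geq T^2$ and $X=T^\eps$. We must show that $N_\pi(\sigma,T)\lessapprox Y^{2-2\sigma}$. This is trivial for $\sigma\leq\frac34$, so suppose that $\sigma>\frac34$.

Let $M(s)=\sum_{n\leq X}\mu_\pi(n)n^{-s}$, and write $L^q(s,\pi)M(s)=1+\sum_{n>X}c(n)n^{-s}$. If $\rho=\beta+i\gamma$ is a zero with $\beta\geq\sigma$ and $|\gamma|\leq T$, then
\[
e^{-1/Y}+\sum_{n>X}\frac{c(n)}{n^\rho}e^{-n/Y}=\frac1{2\pi i}\int_{\re(z)=\frac12-\beta}L^q(\rho+z,\pi)M(\rho+z)Y^z\Gamma(z)\,dz,
\]
because the zero cancels the pole of $\Gamma(z)$ at $0$. So either the integral or the sum has modulus at least $\frac13$. Recall that a unit interval contains $O(\log T)$ ordinates.

In the first case, the bound $M(\frac12+it)\lessapprox1$ and Cauchy--Schwarz give
\[
Y^{2\sigma-1}\lessapprox\int_{|t-\gamma|\leq(\log T)^2}|L(\tfrac12+it,\pi)|^2dt.
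\]
By Theorem \ref{thm:moment}, there are $\lessapprox Y^{2-2\sigma}$ such zeros.

In the second case, some block $N<n\leq2N$ with $X\leq N\leq Y(\log Y)^2$ contributes $\gg1/\log T$ to the sum. Raise this block to a power $k\ll1$ for which $Y^{1/2}\leq N^k\leq Y(\log Y)^2$. By \eqref{eq:RS} and the divisor bound, the squares of the moduli of the resulting coefficients have sum $\lessapprox N^k$. The discrete mean value theorem \cite[Theorem 7.5]{Mon1} bounds the number of these zeros by $\lessapprox(T+N^k)N^{k(1-2\sigma)}$. Since $N^k\geq T$, this is $\lessapprox Y^{2-2\sigma}$, as required. \qed

\section{Proof of Theorem \ref{thm:boxes}}

Write $\mathscr L=\log T$ and $Z_T(x)=\sum_{|\gamma|\leq T}e(x\gamma)$. A unit interval contains $O(\mathscr L)$ ordinates. Hence $\int_u^{u+1}|Z_T(x)|^2dx\ll T\mathscr L^2$ for every $u$, and $Z_T'\ll T^2\mathscr L$. If $|Z_T(x)|>T/\mathscr L$, then $|Z_T|>T/(2\mathscr L)$ on an interval of length $\asymp(T\mathscr L^2)^{-1}$ around $x$. It follows that the part of
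\[
\mathcal E_T=\{x\in\R\colon|Z_T(x)|>T/\mathscr L\}
\]
in any unit interval is covered by $O(\mathscr L^6)$ intervals of length $1/T$.

Let $T_j=\exp(j^{1/3})$. We have $N_\pi(T_{j+1})-N_\pi(T_j)\ll T_j/\log T_j$, so it suffices to prove \eqref{eq:conj} for $T=T_j$.

Let $H=\R^n$ in case (i), and let $H$ be the hyperplane \eqref{eq:hyper} in case (ii). Call $\bm m\in\Z^n$ \emph{free} if $\bm m\cdot\bm\alpha$ is nonconstant on $H$. The gradient of this function along $H$ is then $\gg1$. Inside a fixed bounded subset of $H$, consider the $\bm\alpha$ such that $\bm m\cdot\bm\alpha\in\mathcal E_{T_j}$ for some free $\bm m$ with $\|\bm m\|_\infty\leq(\log T_j)^2$. They are covered by $j^{O(1)}T_j^{\dim H-1}$ balls of radius $1/T_j$. Since $\sum_jj^{O(1)}T_j^{-\eps}$ converges, the $\bm\alpha$ that occur for infinitely many $j$ form a set of Hausdorff dimension at most $\dim H-1$. Fix $\bm\alpha\in H$ outside this set, and let $T=T_j$ be large.

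Let $h_i^\pm$ be Selberg's majorant and minorant of degree $\lfloor\mathscr L^2\rfloor$ for the $i$-th side of $\mathbb B$ \cite[Chapter 1]{Mon2}. Put
\[
h^+=\prod_ih_i^+,\qquad h^-=h^+-\sum_i(h_i^+-h_i^-)\prod_{k\neq i}h_k^+.
\]
Then $h^-\leq\mathbf 1_{\mathbb B}\leq h^+$, and the Fourier coefficients of $h^\pm$ satisfy
\[
c^\pm_{\bm m}=\widehat{\mathbf 1}_{\mathbb B}(\bm m)+O(\mathscr L^{-2}),\qquad c^\pm_{\bm m}\ll\prod_i\max\{1,|m_i|\}^{-1}.
\]
The count in \eqref{eq:conj} lies between the two sums $\sum_{\bm m}c_{\bm m}^\pm Z_T(\bm m\cdot\bm\alpha)$. The term $\bm m=\bm0$ equals $\mathrm{vol}(\mathbb B)N_\pi(T)+O(T/\mathscr L)$. The free terms contribute $O(T(\log\mathscr L)^n/\mathscr L)$. This proves (i).

In case (ii), the terms $\bm m=k\bm b$ with $k\neq0$ remain. For them, $\bm m\cdot\bm\alpha=kx_0$ with $x_0=\frac ac\frac{\log p}{2\pi}$. Our hypothesis on $\bm b$ gives $c^\pm_{k\bm b}\ll k^{-2}$. We use two consequences of \cite[Lemmas 4.2 and 4.3]{BLTZ}, which combine Landau's formula with \eqref{eq:selberg}. First,
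\begin{equation}\label{eq:smallk}
Z_T(kx_0)\ll T(1+k^2/\mathscr L)\qquad(1\leq|k|\leq\mathscr L^{7/8}).
\end{equation}
Second, for fixed $k\geq1$, the ratio $Z_T(kx_0)/T$ tends to $-\Lambda_\pi(p^{al})/(\pi p^{al/2})$ if $k=cl$, and to $0$ if $c\nmid k$. By \eqref{eq:smallk}, the terms with $k_1<|k|\leq\mathscr L^{7/8}$ contribute $O(T/k_1+T\mathscr L^{-1/8})$. Letting $k_1\to\infty$ slowly, we see that the range $0<|k|\leq\mathscr L^{7/8}$ contributes $T\int_{\mathbb B}g_{\pi,\bm\alpha}+o(T)$, uniformly in $\mathbb B$.

For larger $k$, let $K=\lfloor\mathscr L^{1/2}\rfloor$. The Fej\'er kernel is nonnegative, so for every integer $k_2$,
\[
\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)|Z_T((k_2+k)x_0)|^2\leq\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)|Z_T(kx_0)|^2\ll T^2\mathscr L^2,
\]
where the last step uses \eqref{eq:smallk}. Thus the mean of $|Z_T(kx_0)|$ over any $K$ consecutive integers is $O(T\mathscr L^{3/4})$. The terms with $|k|>\mathscr L^{7/8}$ therefore contribute $O(T\mathscr L^{3/4-7/8})=o(T)$. This proves (ii). \qed

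\begin{thebibliography}{BLTZ21}

\bibitem[Bar03]{Bar} E.~M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. \textbf{158} (2003).

\bibitem[BLTZ21]{BLTZ} O.~Beckwith, D.~Liu, J.~Thorner, and A.~Zaharescu, \emph{A zero density estimate and fractional imaginary parts of zeros for $\GL_2$ $L$-functions}, arXiv:2103.01956.

\bibitem[BR10]{BR} J.~Bernstein and A.~Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. \textbf{172} (2010).

\bibitem[Cog04]{Cog} J.~W. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, in Fields Inst. Monogr. 20, Amer. Math. Soc., 2004.

\bibitem[DLY24]{DLY} A.~Dasgupta, W.~H. Leung, and M.~P. Young, \emph{The second moment of the $\GL_3$ standard $L$-function on the critical line}, arXiv:2407.06962.

\bibitem[ET57]{ET} P.~Erd\H os and S.~J. Taylor, \emph{On the set of points of convergence of a lacunary trigonometric series and the equidistribution properties of related sequences}, Proc. London Math. Soc. \textbf{7} (1957).

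\bibitem[FLO12]{FLO} B.~Feigon, E.~Lapid, and O.~Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[FSZ09]{FSZ} K.~Ford, K.~Soundararajan, and A.~Zaharescu, \emph{On the distribution of imaginary parts of zeros of the Riemann zeta function, II}, Math. Ann. \textbf{343} (2009).

\bibitem[FZ05]{FZ} K.~Ford and A.~Zaharescu, \emph{On the distribution of imaginary parts of zeros of the Riemann zeta function}, J. Reine Angew. Math. \textbf{579} (2005).

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Jac10]{Jac} H.~Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. \textbf{178} (2010).

\bibitem[JS81]{JS} H.~Jacquet and J.~A. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981).

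\bibitem[Kos78]{Kos} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978).

\bibitem[Lap08]{Lap} E.~Lapid, \emph{A remark on Eisenstein series}, in Eisenstein series and applications, Progr. Math. 258, Birkh\"auser, 2008.

\bibitem[Mon71]{Mon1} H.~L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem[Mon94]{Mon2} H.~L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, Amer. Math. Soc., 1994.

\bibitem[MS07]{MS} A.~Mukhopadhyay and K.~Srinivas, \emph{A zero density estimate for the Selberg class}, Int. J. Number Theory \textbf{3} (2007).

\bibitem[MV10]{MV} P.~Michel and A.~Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[MW95]{MW} C.~M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

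\bibitem[Nel21]{Nel} P.~D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem[NT21]{NT} J.~Newton and J.~A. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES \textbf{134} (2021).

\bibitem[NV21]{NV} P.~D. Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem[Pre26]{Sp} \emph{The second moment of Rankin--Selberg $L$-functions at special points}, preprint, arXiv:2612.44767.

\bibitem[Tit86]{Tit} E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford Univ. Press, 1986.

\bibitem[YZ13]{YZ} Y.~Ye and D.~Zhang, \emph{Zero density for automorphic $L$-functions}, J. Number Theory \textbf{133} (2013).

\end{thebibliography}

\end{document}
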